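\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ess}{ess}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\hh}{\widehat h}

\title{Equidistribution of small subvarieties and the effective Bogomolov conjecture over complex function fields}
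\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be an abelian variety over the function field $K$ of a complex projective variety. The effective Bogomolov conjecture, formulated over number fields by David and Philippon, predicts that the essential minimum of a transverse subvariety $V$ is at least $c/\omega(V)$, where $\omega(V)$ is the obstruction index. Over function fields, the height gap of Lin, Lu and Yap leaves the dependence on the degree unspecified. We prove the conjectured bound, with no logarithmic loss, whenever the connected monodromy group of $A$ is irreducible over $\RR$ and has no compact factor. This includes the generic principally polarized abelian variety of every dimension. For such $A$, a divisor of degree $\delta$ contains only finitely many points of height at most $c/\delta$. For general $A$ we obtain the bound in every codimension smaller than an invariant of the period map. These results follow from an equidistribution theorem: the complex fibres of $V$ are, on average, uniformly distributed in the fibres of $A$ down to the scale $\hh(V)^{1/2}$.
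\end{abstract}
\tableofcontents

\section{Introduction}
We prove that a subvariety of small canonical height, in a family of abelian varieties with enough variation, is spread uniformly over the fibres. A subvariety of small degree cannot be spread in this way. Comparing the two facts gives the effective Bogomolov conjecture over complex function fields for abelian varieties with large monodromy. We begin with the equidistribution theorem and the idea of its proof, then recall the conjecture, and finally state the height bounds.

\subsection{Small subvarieties in Betti coordinates}\label{sec:intro-betti}
Let $B$ be a normal complex projective variety of dimension $e\ge1$ with an ample line bundle $M$, and put $K=\CC(B)$. Let $A$ be an abelian variety of dimension $g\ge2$ over $K$ with a symmetric ample line bundle $L$. These data define a canonical height $\hh$ on $A(\overline K)$. A \emph{subvariety} will always be an irreducible closed subvariety of $A_{\overline K}$. For a subvariety $V$ of dimension $d$ we write
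\[
\deg V=(L^d\cdot V),\qquad
\hh(V)=\frac{(\widehat L^{\,d+1}\cdot V)}{(d+1)\deg V},
\]
where the numerator is the canonical intersection number recalled in \eqref{eq:tate}.

Fix a smooth dense Zariski open set $B^\circ\subset B$ over which $A$ extends to an abelian scheme $\mathcal A$, and over which the embedding given by $L^{\otimes3}$ extends to a closed embedding of $\mathcal A$ in a product $\mathbb P^\ell\times B^\circ$. Fix a coordinate ball $U$ that is relatively compact in a larger coordinate ball of $B^\circ$. Over $U$ we identify all the spaces $H_1(\mathcal A_t,\RR)$ with one space $H$, and all the lattices $H_1(\mathcal A_t,\mathbb Z)$ with one lattice $\Lambda$. The family is then described by two objects.
\begin{itemize}
\item The \emph{Betti map} $\beta\colon\mathcal A_U\to\TT:=H/\Lambda$ identifies each fibre with a fixed real torus. We give $\TT$ a flat metric and its Haar probability measure $m$.
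\item The \emph{complex structures} $J_t\in\operatorname{End}(H)$, for $t\in U$, record how the fibres vary. They depend real analytically on $t$.
\end{itemize}

\begin{defn}
A real subspace of $H$ is \emph{stable} if it is preserved by $J_t$ for every $t\in U$. We denote by $\nu(A)$ half the smallest real dimension of a nonzero stable subspace.
\end{defn}
Thus $\nu(A)$ is an integer between $1$ and $g$. It does not depend on $U$, and it equals $g$ when the monodromy is large (\S\ref{sec:monodromy}).

Suppose that $V$ is defined over an extension $K'/K$ of degree $N$. Let $\rho\colon B'\to B$ be the normalization of $B$ in $K'$, and let $\mathcal V$ be the closure of $V$ in $\mathcal A\times_BB'$. For general $s\in\rho^{-1}(U)$, the fibre $V_s$ is a complex subvariety of $\mathcal A_{\rho(s)}$. The flat K\"ahler metric given by $L$ induces a volume measure on $V_s$. We normalize it to have mass one and denote its image under $\beta$ by $\mu_s$.

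The \emph{discrepancy} $\disc(\mu)$ of a probability measure $\mu$ on $\TT$ is the least constant such that
\begin{equation}\label{eq:disc}
\Bigl|\int f\,d\mu-\int f\,dm\Bigr|\le\disc(\mu)\,\|f\|_\infty^{1/2}\,\|\nabla^2f\|_\infty^{1/2}
\qquad(f\in C^\infty(\TT)).
\end{equation}
For a bounded function varying at scale $r$, the right-hand side is of order $\disc(\mu)/r$. The discrepancy is therefore the scale above which $\mu$ looks uniform.

\begin{mainthm}\label{thm:equi}
There are a ball $U_0\subset U$, concentric with $U$, and a constant $C>0$ such that every subvariety $V$ with $\codim V<\nu(A)$ satisfies
\begin{equation}\label{eq:equi}
\frac1N\int_{U_0}\sum_{\rho(s)=t}\disc(\mu_s)^2\,dt\le C\,\hh(V).
\end{equation}
Here $dt$ is Lebesgue measure. The constant is independent of $V$ and of its field of definition.
\end{mainthm}

No genericity assumption is made on $V$, and neither its degree nor the ramification of $\rho$ enters the estimate.

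Cantat, Gao, Habegger and Xie proved that if $\hh(V)=0$, then the fibres of $\mathcal V$ do not move in Betti coordinates \cite[Theorem~B$'$]{CGHX}. The proof of Theorem~\ref{thm:equi} begins by making this quantitative: the height bounds the mean square speed of the fibres. Averaging over the translates of a fixed path gives paths along which the fibres move by $O(\hh(V)^{1/2})$. A single fibre is then close to cycles that are holomorphic for each of several complex structures $J_{t_1},\dots,J_{t_k}$.

The second ingredient is that being closed and being holomorphic for all these structures is an overdetermined elliptic system. We use this in dual form. Every test function of mean zero, multiplied by the $d$-th power of the polarization, is the sum of an exact form and of $k$ forms, the $j$-th of which vanishes on all $J_{t_j}$-complex $d$-planes. Each summand has small integral on the fibre, and the theorem follows.

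\subsection{The effective Bogomolov conjecture}\label{sec:intro-conj}
The \emph{essential minimum} $\ess(V)$ is the infimum of the real numbers $\theta$ such that the points of height at most $\theta$ are Zariski dense in $V$. Gubler's function field version of Zhang's inequality gives
\begin{equation}\label{eq:gubler}
\hh(V)\le\ess(V);
\end{equation}
see \cite[Lemma~4.1]{Gubler} and \cite[\S3.2]{CGHX}. A subvariety $V\ne A_{\overline K}$ is \emph{transverse} if it lies in no translate of a proper abelian subvariety. Its \emph{obstruction index} is
\[
\omega(V)=\min_Z\,(\deg Z)^{1/\codim Z},
\]
where $Z$ runs over the subvarieties with $V\subseteq Z\ne A_{\overline K}$. In particular, $\omega(V)$ is at most $(\deg V)^{1/\codim V}$, and at most the degree of any prime divisor containing $V$.

Over number fields, the optimal form of the Bogomolov problem was conjectured by Amoroso and David for tori \cite{AD} and by David and Philippon for abelian varieties \cite{DP07}; see also \cite[\S8]{Viada}. For a fixed abelian variety, its transcription to function fields is the following. The trace must be excluded because constant subvarieties have height zero.

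\begin{conj}[Effective Bogomolov, function field form]\label{conj}
Suppose that the $\overline K/\CC$-trace of $A$ is zero. There is a constant $c>0$ such that every transverse subvariety $V$ satisfies
\[
\ess(V)\ge\frac{c}{\omega(V)}.
\]
\end{conj}

Over number fields, David and Philippon obtained bounds polynomial in the degree \cite{DP02}. The conjectured bound is known up to logarithmic factors for tori \cite{AD,AV}. Galateau proved it up to such factors for abelian varieties under a hypothesis on ordinary primes \cite{Galateau}. These nearly optimal results use congruences for torsion points at many residue characteristics, which have no counterpart over $\CC(B)$.

Over function fields, the positivity of $\ess(V)$ is part of the geometric Bogomolov conjecture. After work of Gubler \cite{Gubler}, Yamaki \cite{Yamaki} and Habegger \cite{Habegger}, that conjecture was proved in characteristic zero in \cite{GH,CGHX}, and in all characteristics by Xie and Yuan \cite{XY22}. Explicit bounds are known for a curve in its Jacobian; see \cite{Cinkir,Yuan,Wilms}. For general subvarieties, the strongest result we know is the following analogue of the gap principle of Gao, Ge and K\"uhne \cite{GGK}.

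\begin{thm}[Lin--Lu--Yap {\cite[Theorem~1.2]{LLY}}, case of characteristic zero]\label{thm:LLY}
Let $B$ be a curve. For each $\delta$ there is a constant $\varepsilon(g,\delta)>0$ such that every transverse subvariety $V$ with finite stabilizer and $\deg V\le\delta$ satisfies $\hh(V)\ge\varepsilon(g,\delta)\,h_{\mathrm{Fal}}(A)$.
\end{thm}

This bound is uniform in $A$. Its proof uses ultraproducts and gives no rate for the decay of $\varepsilon(g,\delta)$ as $\delta$ grows. Conjecture~\ref{conj} asks for the exact rate with $A$ fixed.

\subsection{Applications to essential minima and small points}\label{sec:intro-appl}
Let $\mathfrak h\subset\operatorname{End}(H)$ be the real Lie algebra of the Zariski closure of the monodromy group of $\mathcal A\to B^\circ$. It is semisimple \cite[Corollaire~4.2.9]{Deligne}. We consider the following condition.

\medskip
\noindent\texttt{(M)} The Lie algebra $\mathfrak h$ has no compact factor and acts irreducibly on $H$.
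\medskip

It holds whenever the monodromy is Zariski dense in $\mathrm{Sp}_{2g}$, whether or not it has finite index in $\mathrm{Sp}_{2g}(\mathbb Z)$. Examples are the generic principally polarized abelian variety and the Jacobian of $y^2=(x-t)p(x)$ over $\CC(t)$, with $p$ squarefree of degree $2g$ \cite[\S10.1]{KS}. Under \texttt{(M)}, the variety $A_{\overline K}$ is simple and has trace zero. The transverse subvarieties are then exactly the proper ones of positive dimension.

\begin{mainthm}\label{thm:main}
There is a constant $c>0$, depending only on $(B,M,A,L)$, such that
\begin{equation}\label{eq:main}
\ess(V)\ge\hh(V)\ge\frac{c}{\omega(V)}
\end{equation}
for every subvariety $V$ with $0<\codim V<\nu(A)$. If $A$ satisfies \texttt{(M)}, then $\nu(A)=g$, so Conjecture~\ref{conj} holds for $A$.
\end{mainthm}

The exponent of $\omega(V)$ is optimal (Remark~\ref{rem:sharp}). Since passing to a smaller subvariety does not increase the obstruction index, the same threshold gives finiteness of small points.

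\begin{maincor}\label{cor}
\begin{enumerate}[\rm(i)]
\item Suppose that $A$ satisfies \texttt{(M)}. There is a constant $c>0$ such that, for every subvariety $Z\ne A_{\overline K}$ and every $a\in A(\overline K)$, the set
\[
\{x\in Z(\overline K):\hh(x-a)\le c/\omega(Z)\}
\]
is finite.
\item Suppose that $A$ is isogenous to a product of abelian varieties that satisfy \texttt{(M)} and have dimension at least $n\ge2$. Then \eqref{eq:main} holds whenever $0<\codim V<n$. In particular, $(\widehat L^{\,g}\cdot Z)$ is bounded below, over all prime divisors $Z$, by a positive constant independent of $\deg Z$.
\end{enumerate}
\end{maincor}

We do not prove Conjecture~\ref{conj} for every abelian variety of trace zero. For instance, powers of an elliptic curve have $\nu(A)=1$, and Theorem~\ref{thm:main} says nothing about them. Our constants also depend on $A$, so Theorem~\ref{thm:LLY} is not a consequence of our results.

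Section~\ref{sec:equi} proves Theorem~\ref{thm:equi}. Section~\ref{sec:bound} deduces the height bounds by estimating the volume of a tube around a subvariety. Throughout, $C$ denotes a positive constant that may change from line to line. It depends only on $(B,M,A,L)$ and on the choices made over $U$.

\section{Equidistribution estimates}\label{sec:equi}

\subsection{The Betti form and the speed of the fibres}\label{sec:betti}
We recall the standard properties of the Betti map; see \cite{Mok} and \cite[\S2]{CGHX}. Its level sets are holomorphic sections over $U$. Hence, for $p\in\mathcal A_t$, the differential
\[
d\beta_p\colon T_p\mathcal A\longrightarrow(H,J_t)
\]
is complex linear. The class $c_1(L)$ is represented on every fibre by the same constant symplectic form $E\in\bigwedge^2H^*$. Each $J_t$ preserves $E$, and
\[
\langle x,y\rangle_t=E(x,J_ty)
\]
is a scalar product. These scalar products are uniformly comparable for $t\in U$. The \emph{Betti form} $\Omega=\beta^*E$ is a semipositive $(1,1)$-form on $\mathcal A_U$, and $[n]^*\Omega=n^2\Omega$.

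Let $\kappa$ be the K\"ahler form on $B^\circ$ obtained from a projective embedding by a power of $M$, scaled to represent $c_1(M)$. Let $\alpha$ be the K\"ahler form $\frac13\omega_{\mathrm{FS}}+\kappa$ on $\mathcal A\subset\mathbb P^\ell\times B^\circ$. We omit pullbacks from the notation. Tate's limit takes the form
\begin{equation}\label{eq:tate}
(\widehat L^{\,d+1}\cdot V)=\lim_{n\to\infty}\frac1{N\,n^{2d+2}}\int_{\mathcal V}([n]^*\alpha)^{d+1}\wedge\kappa^{e-1};
\end{equation}
see \cite[\S3.1]{CGHX}. In analogy with the partial heights of points in \cite{XY23}, put
\[
\hh_U(V)=\frac1{N(d+1)\deg V}\int_{\mathcal V_U}\Omega^{d+1}\wedge\kappa^{e-1},
\]
where $\mathcal V_U$ is the part of $\mathcal V$ above $U$. The next lemma is the argument of \cite[Theorem~B]{CGHX}.

\begin{lem}\label{lem:partial}
We have $\hh_U(V)\le C\,\hh(V)$.
\end{lem}
\begin{proof}
By compactness, $\Omega\le C\alpha$ on $\mathcal A_U$. Pulling back by $[n]$ gives $\Omega\le Cn^{-2}[n]^*\alpha$. All the forms involved are semipositive. We may therefore take the $(d+1)$-st power, multiply by $\kappa^{e-1}$ and integrate over $\mathcal V_U$. Letting $n\to\infty$ and using \eqref{eq:tate} gives the claim.
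\end{proof}

Choose a projective resolution $\widetilde{\mathcal V}\to\mathcal V$. There is a proper Zariski closed set $Y\subset B^\circ$, depending on $V$, such that the following hold above $B^\circ\setminus Y$:
\begin{itemize}
\item the map $\rho$ is \'etale, and $\widetilde{\mathcal V}\to B'$ is a proper submersion;
\item each $V_s$ is an irreducible variety of dimension $d$ and degree $\deg V$;
\item the resolution is an isomorphism over a dense Zariski open subset $V_s^\circ$ of each $V_s$.
\end{itemize}
Let $t=\rho(s)\in U\setminus Y$ and $p\in V_s^\circ$. The differential $d\beta_p$ is injective on $T_pV_s$. Consequently
\[
Q_p=\{\xi\in T_p\mathcal V:\ d\beta_p(\xi)\perp d\beta_p(T_pV_s)\}
\]
is a complex complement of $T_pV_s$ in $T_p\mathcal V$, where orthogonality refers to $\langle\,,\rangle_t$. It projects isomorphically onto $T_tB$. Under this identification, $d\beta_p|_{Q_p}$ becomes a complex linear map
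\[
v_p\colon T_tB\longrightarrow(H,J_t).
\]
This is the normal velocity of the fibre in Betti coordinates. Let $\|v_p\|$ be its Hilbert--Schmidt norm with respect to $\kappa$ and $\langle\,,\rangle_t$, and set
\[
\mathcal E(s)=\frac1{\deg V}\int_{V_s}\|v_p\|^2\,\Omega^d.
\]
For a smooth complex-valued $2d$-form $\varphi$ on $\TT$, set
\[
F_\varphi(s)=\frac1{\deg V}\int_{V_s}\beta^*\varphi.
\]
Since $\int_{V_s}\Omega^d=\deg V$, we have $F_{fE^d}(s)=\int f\,d\mu_s$.

\begin{lem}\label{lem:speed}
We have
\begin{equation}\label{eq:energy}
\frac1N\int_{U}\sum_{\rho(s)=t}\mathcal E(s)\,dt\le C\,\hh_U(V).
\end{equation}
Moreover, $F_\varphi$ is smooth on $\rho^{-1}(U\setminus Y)$, and in the coordinates of $U$ it satisfies
\begin{equation}\label{eq:derivative}
|dF_\varphi(s)|\le C\,\|d\varphi\|_\infty\,\mathcal E(s)^{1/2}.
\end{equation}
\end{lem}
\begin{proof}
The decomposition $T_p\mathcal V=T_pV_s\oplus Q_p$ is orthogonal for $\Omega$, and $\Omega$ restricts to $v_p^*E$ on $Q_p$. The form $\kappa$ has kernel $T_pV_s$, and $Q_p$ has dimension $e$. Hence, at $p$,
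\[
\Omega^{d+1}\wedge\kappa^{e-1}
=(d+1)\,(\Omega|_{V_s})^d\wedge v_p^*E\wedge\kappa^{e-1}
=\frac{d+1}{e}\,\|v_p\|^2\,(\Omega|_{V_s})^d\wedge\kappa^e.
\]
Integrating first along the fibres gives
\[
\hh_U(V)=\frac1{eN}\int_{\rho^{-1}(U)}\mathcal E\,\kappa^e.
\]
Since $\kappa^e$ is comparable with Lebesgue measure on $U$, this proves \eqref{eq:energy}.

We may compute $F_\varphi$ on the fibres of the proper submersion $\widetilde{\mathcal V}\to B'$. It is therefore smooth, and $dF_\varphi$ is the fibre integral of $\beta^*d\varphi$ divided by $\deg V$. For a real tangent vector $a\in T_tB$, the integrand for $dF_\varphi(a)$ is the restriction to the fibre of the contraction of $\beta^*d\varphi$ with a lift of $a$. This restriction does not depend on the lift. On $V_s^\circ$, which has full measure, we use the lift in $Q_p$. We obtain
\[
|dF_\varphi(a)|\le\frac{C\|d\varphi\|_\infty}{\deg V}\int_{V_s}|v_p(a)|\,\Omega^d.
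\]
The Cauchy--Schwarz inequality gives \eqref{eq:derivative}.
\end{proof}

\subsection{Decomposition of test forms}\label{sec:decomposition}
Fix an integer $d$ with $g-\nu(A)<d\le g$. For $J\in\operatorname{End}(H)$, define an endomorphism $D_J$ of $\bigwedge^{2d}H^*$ by
\[
(D_J\varphi)(x_1,\dots,x_{2d})=\sum_{i=1}^{2d}\varphi(x_1,\dots,Jx_i,\dots,x_{2d}).
\]
Suppose that $J$ is a complex structure and that $P$ is a $J$-complex subspace of real dimension $2d$. Then
\begin{equation}\label{eq:vanishing}
(D_J\varphi)|_P=\operatorname{tr}(J|_P)\,\varphi|_P=0.
\end{equation}

Choose $t_1,\dots,t_k\in U$, with $t_1$ the centre of $U$, such that $J_{t_1},\dots,J_{t_k}$ span the same vector space as all the $J_t$ with $t\in U$. For small $\zeta\in\CC^e$ write $D_{j,\zeta}=D_{J_{t_j+\zeta}}$. The following lemma is the only place where the codimension of $V$ is used.

\begin{lem}\label{lem:symbol}
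There is an $\epsilon>0$ with the following property. For $|\zeta|\le\epsilon$ and $n\in H^*\setminus\{0\}$, there are forms $\psi(n,\zeta)\in\bigwedge^{2d-1}H^*$ and $\varphi_j(n,\zeta)\in\bigwedge^{2d}H^*$, depending smoothly on $(n,\zeta)$, such that
\begin{equation}\label{eq:symbol}
E^d=n\wedge\psi(n,\zeta)+\sum_{j=1}^kD_{j,\zeta}\,\varphi_j(n,\zeta).
\end{equation}
As functions of $n$, the form $\psi$ is positively homogeneous of degree $-1$, and each $\varphi_j$ is positively homogeneous of degree $0$.
\end{lem}
\begin{proof}
Consider the linear map
\[
S_{n,\zeta}\colon(\psi,\varphi_1,\dots,\varphi_k)\longmapsto n\wedge\psi+\sum_jD_{j,\zeta}\varphi_j
\]
with values in $\bigwedge^{2d}H^*$. We first show that $S_{n,0}$ is surjective for every $n\ne0$.

Let $w\in\bigwedge^{2d}H$ annihilate its image, and let $P\subset H$ be the smallest subspace with $w\in\bigwedge^{2d}P$. The contraction of $w$ with $n$ is zero, so $P\subset\ker n$. In particular $P\ne H$.

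Each $J_{t_j}$, acting as a derivation, also kills $w$. Hence $w$ is fixed by the group $\exp(\RR J_{t_j})$, which contains the linear automorphism $J_{t_j}=\exp(\frac\pi2J_{t_j})$. By minimality, $P$ is preserved by every $J_{t_j}$. By the choice of the points $t_j$, it is stable.

The orthogonal complement of $P$ for $E$ is then a nonzero stable subspace, so
\[
\dim_\RR P\le2g-2\nu(A)<2d.
\]
This forces $w=0$ and proves surjectivity.

Surjectivity is an open condition and the unit sphere of $H^*$ is compact. Thus $S=S_{n,\zeta}$ is surjective for $|n|=1$ and $|\zeta|\le2\epsilon$, provided that $\epsilon$ is small. After fixing scalar products, take the solution $S^*(SS^*)^{-1}E^d$, which is smooth in $(n,\zeta)$. Extending it to all $n\ne0$ with the stated homogeneities preserves \eqref{eq:symbol}.
\end{proof}

For $n$ in the dual lattice $\Lambda^*$, put $\chi_n(x)=e^{2\pi in(x)}$. If $a$ is a function on $H^*\setminus\{0\}$ and $f\in C^\infty(\TT)$, write
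\[
T_af=\sum_{n\in\Lambda^*\setminus\{0\}}a(n)\,\widehat f(n)\,\chi_n.
\]
We need a standard Littlewood--Paley estimate. We include the proof because it is what avoids a logarithmic loss in Theorem~\ref{thm:main}.

\begin{lem}\label{lem:multiplier}
If $a$ is smooth and positively homogeneous of degree $1$, then
\[
\|T_af\|_\infty\le C_a\,\|f\|_\infty^{1/2}\,\|\nabla^2f\|_\infty^{1/2}.
\]
The constant $C_a$ is bounded in terms of finitely many derivatives of $a$ on the unit sphere.
\end{lem}
\begin{proof}
Choose a smooth function $\vartheta$ supported in $\{1/2\le|n|\le2\}$ such that $\sum_\lambda\vartheta(n/\lambda)=1$ for $n\ne0$, where $\lambda$ runs over $2^{\mathbb Z}$. Put $b=a\vartheta$ and $b_1(n)=b(n)/|n|^2$. Then
\[
a(n)\vartheta(n/\lambda)=\lambda\,b(n/\lambda)=\lambda^{-1}b_1(n/\lambda)\,|n|^2.
\]
The multiplier $b(n/\lambda)$ is convolution with the periodization of a dilate of the inverse Fourier transform of $b$. Its norm on $L^\infty(\TT)$ is at most the $L^1$-norm of that transform, independently of $\lambda$. The same holds for $b_1$, while $|n|^2$ acts as a multiple of the Laplacian. The part of $T_af$ indexed by $\lambda$ therefore has supremum at most
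\[
C_a\min\{\lambda\|f\|_\infty,\ \lambda^{-1}\|\nabla^2f\|_\infty\}.
\]
We may assume that $f$ is nonconstant. Use the first bound for $\lambda^2\le\|\nabla^2f\|_\infty/\|f\|_\infty$ and the second bound for the remaining $\lambda$. Summing the two geometric series proves the lemma.
\end{proof}

\subsection{Averaging over parallel paths}\label{sec:averaging}
We now compare the fibres above the points $t_j+\zeta$. We have no control on the set $Y$ or on the places where $\mathcal E$ is large, so we average over parallel paths. This is the classical length--area device; compare its use for loops on punctured surfaces in \cite[\S2.2]{Dolce}.

\paragraph{Proof of Theorem~\ref{thm:equi}.}
There are finitely many possible dimensions $d$, so we may fix one. Choose a polygonal path $\gamma\colon[0,1]\to U$ and times $\tau_j$ with $\tau_1=0$ and $\gamma(\tau_j)=t_j$. Decrease the number $\epsilon$ of Lemma~\ref{lem:symbol} so that $\gamma+\zeta$ lies in $U$ for $|\zeta|\le\epsilon$. Let $U_0$ be the ball of centre $t_1$ and radius $\epsilon$. None of these choices depends on $V$.

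\medskip\noindent\emph{Step 1: The displacement along a lifted path.}
The set $Y\cap U$ has real dimension at most $2e-2$. The parameters $\zeta$ for which $\gamma+\zeta$ meets $Y$ therefore form a set of measure zero, which we discard.

For any other $\zeta$ and any $s\in\rho^{-1}(t_1+\zeta)$, the path $\gamma+\zeta$ has a unique lift $\gamma_s$ starting at $s$. Put
\[
s_j=\gamma_s(\tau_j),\qquad
\eta(s)=\Bigl(\int_0^1\mathcal E(\gamma_s(\tau))\,d\tau\Bigr)^{1/2}.
\]
Integrating \eqref{eq:derivative} along $\gamma_s$ and applying the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:displacement}
|F_\varphi(s)-F_\varphi(s_j)|\le C\,\eta(s)\,\|d\varphi\|_\infty
\qquad(1\le j\le k)
\end{equation}
for every smooth $2d$-form $\varphi$ on $\TT$.

For fixed $\tau$, the map $s\mapsto\gamma_s(\tau)$ is a bijection from the fibre of $\rho$ above $t_1+\zeta$ to the fibre above $\gamma(\tau)+\zeta$. By Tonelli's theorem and \eqref{eq:energy},
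\begin{equation}\label{eq:mean}
\frac1N\int_{U_0}\sum_{\rho(s)=t}\eta(s)^2\,dt
=\int_0^1\frac1N\int_{|\zeta|<\epsilon}\ \sum_{\rho(s')=\gamma(\tau)+\zeta}\mathcal E(s')\,d\zeta\,d\tau
\le C\,\hh_U(V).
\end{equation}

\medskip\noindent\emph{Step 2: Splitting a test function.}
Keep $\zeta$ and $s$ fixed, and let $f\in C^\infty(\TT)$. With sums over $n\in\Lambda^*\setminus\{0\}$, define
\[
\Psi=\frac1{2\pi i}\sum_n\widehat f(n)\,\chi_n\,\psi(n,\zeta),\qquad
\Phi_j=\sum_n\widehat f(n)\,\chi_n\,D_{j,\zeta}\varphi_j(n,\zeta).
\]
These are smooth forms, because $\widehat f$ decreases rapidly. Since $d\chi_n=2\pi i\,\chi_n\,n$, the identity \eqref{eq:symbol} gives
\begin{equation}\label{eq:split}
\bigl(f-\widehat f(0)\bigr)E^d=d\Psi+\sum_{j=1}^k\Phi_j.
\end{equation}

Stokes' theorem on the resolution of $V_s$ gives $F_{d\Psi}(s)=0$. The point $s_j$ lies above $t_j+\zeta$, so the tangent spaces of $\beta(V_{s_j})$ are complex for $J_{t_j+\zeta}$. By \eqref{eq:vanishing}, we have $F_{\Phi_j}(s_j)=0$. Integrating \eqref{eq:split} over $V_s$ therefore yields
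\begin{equation}\label{eq:difference}
\int f\,d\mu_s-\int f\,dm=\sum_{j=1}^k\bigl(F_{\Phi_j}(s)-F_{\Phi_j}(s_j)\bigr).
\end{equation}

\medskip\noindent\emph{Step 3: The discrepancy bound.}
The coefficients of $d\Phi_j$ are of the form $T_af$, where $a$ is a coefficient of
\[
2\pi i\,n\wedge D_{j,\zeta}\varphi_j(n,\zeta).
\]
These functions are homogeneous of degree $1$ in $n$. Their derivatives on the unit sphere are bounded uniformly for $|\zeta|\le\epsilon$. Lemma~\ref{lem:multiplier} gives
\[
\|d\Phi_j\|_\infty\le C\,\|f\|_\infty^{1/2}\,\|\nabla^2f\|_\infty^{1/2}.
\]
Together with \eqref{eq:displacement} and \eqref{eq:difference}, this shows that $\disc(\mu_s)\le C\eta(s)$. The function $s\mapsto\disc(\mu_s)$ is measurable, being a supremum of continuous functions on $\rho^{-1}(U\setminus Y)$. Hence \eqref{eq:mean} gives
\begin{equation}\label{eq:equi-local}
\frac1N\int_{U_0}\sum_{\rho(s)=t}\disc(\mu_s)^2\,dt\le C\,\hh_U(V).
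\end{equation}
Lemma~\ref{lem:partial} completes the proof.\qed

\section{Bounding the essential minimum}\label{sec:bound}

\subsection{The lower bound}\label{sec:lower}
For a nonempty closed set $X\subset\TT$ and $r>0$, write
\[
X^{(r)}=\{x\in\TT:\dist(x,X)\le r\}.
\]
We will bound the measure of this set from below using the discrepancy, and from above using the degree.

\paragraph{Proof of \eqref{eq:main}.}
The first inequality is \eqref{eq:gubler}. For the second, choose a subvariety $Z\supseteq V$ of codimension $q\ge1$ such that $\omega(V)=(\deg Z)^{1/q}$. Take $K'$ large enough that both $V$ and $Z$ are defined over it.

\medskip\noindent\emph{Step 1: Choice of a fibre.}
For almost every $s\in\rho^{-1}(U_0)$, the fibre $Z_s$ contains $V_s$, has codimension $q$ and has degree $\deg Z$. By \eqref{eq:equi-local}, we can choose such an $s$ with
\begin{equation}\label{eq:good-fibre}
\disc(\mu_s)^2\le C\,\hh_U(V).
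\end{equation}
Put $X=\beta(Z_s)$. This set contains the support of $\mu_s$.

\medskip\noindent\emph{Step 2: A lower bound for the tube.}
Fix a smooth probability density supported in the unit ball of $H$, and rescale it to the ball of radius $r$. Let $f$ be its convolution with the indicator function of $\TT\setminus X^{(r)}$. Then
\[
0\le f\le1,\qquad f|_X=0,\qquad\int f\,dm=1-m(X^{(r)}),\qquad\|\nabla^2f\|_\infty\le Cr^{-2}.
\]
Applying \eqref{eq:disc} to $f$ gives
\begin{equation}\label{eq:tube-lower}
1-m(X^{(r)})\le\frac{C\disc(\mu_s)}{r}.
\end{equation}

\medskip\noindent\emph{Step 3: An upper bound for the tube.}
Use the flat K\"ahler metric $\langle\,,\rangle_t$, where $t=\rho(s)$. It is uniformly comparable with the fixed metric on $\TT$, and its injectivity radius is uniformly bounded below. For this metric the total volume of $Z_s$ is $\deg Z/(g-q)!$.

Let $r$ be smaller than the injectivity radius, and choose a maximal $r$-separated subset of $Z_s$. The open balls of radius $r/2$ about its points are disjoint. By Lelong's inequality \cite[Chapter~III, \S5]{Demailly}, each meets $Z_s$ in a set of volume at least
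\[
\frac{\pi^{g-q}}{(g-q)!}\,(r/2)^{2(g-q)}.
\]
There are therefore at most $C(\deg Z)\,r^{-2(g-q)}$ such points. By maximality, the balls of radius $2r$ about them cover the $r$-neighbourhood of $Z_s$.

Returning to the fixed metric, we find constants $r_0>0$ and $C_1>0$ such that
\begin{equation}\label{eq:tube-upper}
m(X^{(r)})\le C_1(\deg Z)\,r^{2q}=C_1\bigl(\omega(V)\,r^2\bigr)^q
\qquad(0<r\le r_0).
\end{equation}

\medskip\noindent\emph{Step 4: Comparison.}
Choose $0<r_1\le\min\{1,r_0\}$ with $C_1r_1^2\le1/2$, and put $r=r_1\,\omega(V)^{-1/2}$. Since $\omega(V)\ge1$, we have $r\le r_0$. Then \eqref{eq:tube-upper} gives $m(X^{(r)})\le1/2$, and \eqref{eq:tube-lower} gives $r\le C\disc(\mu_s)$. Combining this with \eqref{eq:good-fibre} and Lemma~\ref{lem:partial}, we obtain
\begin{equation}\label{eq:local-main}
\frac1{\omega(V)}\le C\,\hh_U(V)\le C'\,\hh(V),
\end{equation}
with constants independent of $V$.\qed

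\subsection{Monodromy and small points}\label{sec:monodromy}
Let $\mathfrak j\subset\operatorname{End}(H)$ be the real span of the operators $J_t$ with $t\in U$. A subspace is stable exactly when $\mathfrak j$ preserves it.

The map $t\mapsto J_t$ extends real analytically to the universal cover of $B^\circ$. A linear relation that holds on an open subset of this cover holds everywhere. Thus $\mathfrak j$ is also the span of all the values of the extended map. It follows that $\nu(A)$ is independent of $U$. It also follows that conjugation by the monodromy group preserves $\mathfrak j$, and hence
\begin{equation}\label{eq:bracket}
[\mathfrak h,\mathfrak j]\subset\mathfrak j.
\end{equation}

\begin{prop}\label{prop:nu}
If $A$ satisfies \texttt{(M)}, then $\nu(A)=g$. If $A$ is isogenous to $A_1\times\dots\times A_l$, then $\nu(A)=\min_i\nu(A_i)$.
\end{prop}
\begin{proof}
The connected algebraic monodromy group is normal in the generic Mumford--Tate group \cite[Theorem~1]{Andre}. The real points of the latter contain all the circles $\exp(\RR J_t)$. Hence each $J_t$ acts on the semisimple algebra $\mathfrak h$ as a derivation, and so preserves each of its simple ideals.

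Let $\mathfrak a$ be such an ideal. By \eqref{eq:bracket},
\[
[\mathfrak a,\mathfrak j]\subset\mathfrak a\cap\mathfrak j.
\]
In particular $\mathfrak a\cap\mathfrak j$ is an ideal of $\mathfrak a$. If it were zero, then $\mathfrak a$ would commute with $J_t$. Since $\mathfrak a$ preserves $E$, it would preserve the scalar product $\langle\,,\rangle_t$ and would be compact, contrary to \texttt{(M)}. Thus $\mathfrak a\subset\mathfrak j$ for every $\mathfrak a$, that is, $\mathfrak h\subset\mathfrak j$. Every stable subspace is therefore preserved by $\mathfrak h$. By irreducibility it is $0$ or $H$, which proves the first assertion.

For the second, the isogeny identifies $H$ with a direct sum $\bigoplus_iH_i$ compatible with all the $J_t$. A stable subspace of one $H_i$ is stable in $H$. Conversely, a nonzero stable subspace of $H$ has a nonzero stable projection to some $H_i$, of no larger dimension.
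\end{proof}

Together with \S\ref{sec:lower}, this completes the proof of Theorem~\ref{thm:main}.

\paragraph{Proof of Corollary~\ref{cor}.}
For (i), let $c_0$ be the constant of Theorem~\ref{thm:main} and put $c=c_0/2$. Translation preserves degrees and obstruction indices, so we may replace $Z$ by $Z-a$ and assume that $a=0$.

Suppose that the set in (i) is infinite. Its Zariski closure then has an irreducible component $W\subseteq Z$ of positive dimension. The points of height at most $c/\omega(Z)$ are dense in $W$, so
\[
\ess(W)\le\frac{c}{\omega(Z)}.
\]
On the other hand, $\omega(W)\le\omega(Z)$, and $0<\codim W<g=\nu(A)$. Theorem~\ref{thm:main} gives
\[
\ess(W)\ge\frac{c_0}{\omega(W)}\ge\frac{2c}{\omega(Z)},
\]
which is a contradiction.

For (ii), Proposition~\ref{prop:nu} gives $\nu(A)\ge n$, so Theorem~\ref{thm:main} applies. If $Z$ is a prime divisor, then $\omega(Z)=\deg Z$, and
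\[
(\widehat L^{\,g}\cdot Z)=g\,(\deg Z)\,\hh(Z)\ge g\,c_0.\eqno\qed
\]

\begin{rem}\label{rem:sharp}
The dependence on $\omega(V)$ in Theorem~\ref{thm:main} cannot be improved in any admissible codimension $q$. Fix $V$ of codimension $q$, and let $V_n$ be an irreducible component of $[n]^{-1}(V)$. Then
\[
\ess(V_n)=n^{-2}\ess(V),\qquad\deg V_n\le n^{2q}\deg V.
\]
Hence $\omega(V_n)\ess(V_n)$ is bounded above, while $\omega(V_n)\to\infty$ by \eqref{eq:main}.
\end{rem}

\begin{rem}
By \eqref{eq:local-main}, the lower bound already holds for the part of the height that lies above an arbitrarily small ball $U$, with a constant depending on $U$. The argument uses no information about the degenerate fibres.

It also never uses the irreducibility of $V$ in an essential way, and this explains the restriction on the codimension. If $A=A_1\times A_2$, where both factors satisfy \texttt{(M)} and $\dim A_1\ge\dim A_2$, then $A_1\times\{0\}$ has codimension $\nu(A)$ and height zero. The remaining cases of Conjecture~\ref{conj} require a further argument that distinguishes a transverse subvariety from a nearby union of such cosets.
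\end{rem}

\end{document}
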